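# Strong solutions of the Navier–Stokes equations with transport noise and no-slip boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the existence problem for strong solutions of the Navier–Stokes equations with transport or Lie-transport noise on a smooth bounded domain with no-slip boundary conditions. In three dimensions we prove local well-posedness in the Serrin class, for data in a critical space containing the solenoidal $H^{1/2}$ fields. The noise may have any size and need not satisfy any boundary condition. For noise tangent to the boundary, in two and three dimensions, $H^1$ data give solutions in $C_tH^1\cap L^2_tH^s$ for every $s<3/2$. This is sharp: unless the noise consists of rigid motions, the solution with generic $H^1$ datum is not in $L^2_tH^{3/2}$ on any initial time interval. In particular, strong solutions in the classical $L^2_tH^2$ sense do not exist in general.

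## 1. Introduction

Let $\mathcal O\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded connected open set with smooth boundary and unit normal $\nu$. We study
$$
du=(\Delta u-u\cdot\nabla u)\,dt+\sum_{n\ge1}B_nu\circ dW_n-\nabla d\pi,\qquad \operatorname{div}u=0,\qquad u|_{\partial\mathcal O}=0, \tag{1}
$$
where
$$
B_nv=\zeta_n\cdot\nabla v+\theta\,(D\zeta_n)^{\mathsf T}v,\qquad (D\zeta)_{ik}=\partial_k\zeta_i,\qquad\theta\in\{0,1\}.
$$
The $W_n$ are independent Brownian motions on a stochastic basis satisfying the usual conditions. The case $\theta=0$ is transport noise, and $\theta=1$ is Holm's Lie-transport noise [14]. The size of the $\zeta_n$ will be unrestricted, so taking the viscosity equal to one loses nothing.

### 1.1. The problem and previous results

Without a boundary, local well-posedness is known: see Mikulevicius–Rozovskii [20] and, in critical spaces, Agresti–Veraar [1] and Aydın–Xu [3]. For Navier slip conditions, Goodair [10] constructed strong solutions in two dimensions, and Zhao [23] proved delayed blow-up in three.

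For the no-slip condition, the existence of global strong solutions in two dimensions and of local strong solutions in three is stated as open by Goodair–Crisan [13] and Goodair [11, 12]. The obstacle is that the Leray projection destroys zero boundary values. The best results known to us are the following.

- Weak solutions exist, and they are unique when $d=2$; see [13].
- Glatt-Holtz and Ziane [9] construct strong solutions when the projected noise preserves the no-slip condition. This excludes (1).
- Agresti and Veraar [2] point out that *small* transport noise can be treated by perturbing maximal regularity for the Stokes operator.
- For $d=2$, convex polygons and *small* transport noise, Li and Zhou [17] prove $u\in C_tH^\varrho\cap L^2_tH^{1+\varrho}$ for some $\varrho\in(0,1/2)$. They also explain why more than $3/2$ derivatives should not be expected.
- Cotter and Gyöngy [4] prove conditional uniqueness theorems on Lipschitz domains, for solutions assumed to lie in a Serrin or Morrey class.

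### 1.2. Setting

Throughout we assume
$$
\operatorname{div}\zeta_n=0,\qquad \sum_n\gamma_n^2<\infty,\qquad\text{where }\gamma_n:=\|\zeta_n\|_{W^{1+\theta,\infty}}. \tag{H}
$$
We write $\|\cdot\|_q$ for the $L^q$ norm, and $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product. Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the space $C^\infty_{c,\sigma}$ of divergence-free test fields, with $\|v\|_V=\|\nabla v\|$. Thus $V\subset H\subset V^*$. Let $P:L^2\to H$ be the Leray projection and $A$ the Stokes operator.

Define operators from $V$ to $H$ by
$$
L_n=PB_n,\qquad L_n'=P(-\zeta_n\cdot\nabla+\theta D\zeta_n).
$$
The identity $(L_nv,w)=(v,L_n'w)$ on $V\times V$ extends $L_n$ to a map $H\to V^*$. Put
$$
\mathcal A=A-\tfrac12\sum_nL_n^2:V\to V^*.
$$
For a matrix field $F\in L^2$, define $\operatorname{Div}F\in V^*$ by $\langle\operatorname{Div}F,\psi\rangle=-\int F:D\psi$. As usual, (1) means its Itô form
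$$
du+\mathcal Au\,dt=-\operatorname{Div}(u\otimes u)\,dt+\sum_nL_nu\,dW_n,\qquad u(0)=u_0. \tag{2}
$$
We take $u_0$ deterministic.

**Definition.** Let $\sigma$ be a bounded stopping time. A pair $(u,\sigma)$ is a *Serrin solution* if $u$ is adapted, has paths in
$$
C([0,\sigma];H)\cap L^2(0,\sigma;V)\cap L^4(0,\sigma;L^{2d}),
$$
and satisfies (2) in $V^*$ on $[0,\sigma]$. It is an *$H^2$ solution* if its paths also lie in $L^\infty(0,\sigma;V)\cap L^2(0,\sigma;H^2)$.

Without noise the two notions coincide for $u_0\in V$, and both are called strong solutions. With noise they turn out to differ, and we decide existence for each.

Our function spaces measure regularity along the boundary. Choose finitely many smooth charts with coordinates $y=(y',y_d)\in(-3,3)^d$, such that the cubes $(-1,1)^d$ cover $\overline{\mathcal O}$. Each chart either lies inside $\mathcal O$ or describes $\mathcal O$ as $\{y_d>0\}$. Fix $\chi\in C_c^\infty((-3,3)^d)$ equal to one on $[-2,2]^d$. Let $(Z_j)$ be the finite family consisting of

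- the fields $\chi\partial_{y_k}$, $k\le d$, in the interior charts;
- the fields $\chi\partial_{y_k}$, $k<d$, and $\chi y_d\partial_{y_d}$ in the boundary charts.

These fields are tangent to $\partial\mathcal O$. Write $\phi^j_h$ for their flows and $\delta^j_hf=f\circ\phi^j_h-f$. For $X=L^q$ or $H^1$, define $X_\star$ by the norm
$$
\|f\|_{X_\star}^2=\|f\|_X^2+\sum_j\int_0^1\|\delta_h^jf\|_X^2\,\frac{dh}{h^2}.
$$
Set $H_\star=H\cap L^2_\star$ and $V_\star=V\cap H^1_\star$.

We have $\|\delta^j_hf\|\le C\|f\|$ and $\|\delta^j_hf\|\le Ch\|f\|_{H^1}$. Real interpolation therefore gives
$$
H\cap H^{1/2}\hookrightarrow H_\star .
$$
When $d=3$, half a tangential derivative is critical for the Navier–Stokes scaling.

### 1.3. Results

**Theorem 1 (well-posedness).** *Assume (H) and let $u_0\in H_\star$. There are a stopping time $\tau\in(0,\infty]$, bounded stopping times $\tau_m<\tau$ increasing to $\tau$, and a process $u$ with the following properties.*

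**(a)** *Each $(u,\tau_m)$ is a Serrin solution, and $u\in C([0,\tau);H_\star)\cap L^2_{\rm loc}([0,\tau);V_\star)$ a.s. Every Serrin solution $(v,\sigma)$ with datum $u_0$ satisfies $\sigma<\tau$ and $v=u$ on $[0,\sigma]$ a.s.*

**(b)** *If $d<q\le\infty$ and $2/p+d/q=1$, then $\int_0^\tau\|u\|_q^p\,dt=\infty$ a.s. on $\{\tau<\infty\}$. If $d=2$, then $\tau=\infty$ a.s.*

**(c)** *$\mathbb P(\tau\le T)\le C_T\|u_0\|_{H_\star}^2$. If $\theta=0$, then $\mathbb P(\tau<\infty)\le C\|u_0\|_{H_\star}^2$.*

**(d)** *There is a stopping time $0<\sigma<\tau$ such that, for the solution $(v,\tau')$ with any datum $v_0\in H_\star$ and for $0<\eta\le1$,*
$$
\mathbb P\Big(\tau'>\sigma,\ \sup_{t\le\sigma}\|u-v\|_{H_\star}\le\eta\Big)\ge1-C\eta^{-2}\|u_0-v_0\|_{H_\star}^2.
$$

**(e)** *If $u_0\in V$, then a.s. $Z_j\cdot\nabla u\in L^\infty_{\rm loc}([0,\tau);L^2)\cap L^2_{\rm loc}([0,\tau);H^1_0)$ for all $j$. In particular $u\in L^2_{\rm loc}([0,\tau);H^2_{\rm loc}(\mathcal O))$.*

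**(f)** *Let $\theta=0$. Let $v$ be a Leray–Hopf solution, that is, an adapted solution of (2) with paths in $C_w([0,T];H)\cap L^2(0,T;V)$ such that a.s. $\|v(t)\|^2+2\int_0^t\|v\|_V^2\le\|u_0\|^2$ for all $t$. Then $v=u$ on $[0,T\wedge\tau)$ a.s.*

The next two theorems use the usual impermeability condition on the noise:
$$
\zeta_n\cdot\nu=0\ \text{ on }\partial\mathcal O,\qquad\sum_n\|\zeta_n\|_{W^{2,\infty}}^2<\infty. \tag{T}
$$
Define
$$
M_n=D\zeta_n+\theta(D\zeta_n)^{\mathsf T},\qquad V_c=\{v\in V:\ P(M_nv)\in V\text{ for all }n\}.
$$
Since $P$ is bounded on $H^1$, the set $V_c$ is a closed subspace of $V$.

**Theorem 2 (regularity up to the boundary).** *Assume (H) and (T), and let $u_0\in V$. Almost surely,*
$$
u\in C([0,\tau);V)\cap L^2_{\rm loc}([0,\tau);H^s)\qquad\text{for every }s<3/2.
$$
*Moreover, almost surely the following holds for all $0\le t_1<t_2<\tau$: if $u\in L^2(t_1,t_2;H^{3/2})$, then $u(t)\in V_c$ for all $t\in[t_1,t_2]$.*

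When $\theta=1$ or $d=2$, call the noise *rigid* if $D\zeta_n+(D\zeta_n)^{\mathsf T}=0$ for all $n$. When $\theta=0$ and $d=3$, call it rigid only if all $\zeta_n$ vanish. Under (T), nonzero rigid noise requires a rotationally symmetric domain.

**Theorem 3 (the $H^2$ problem).** *Assume (H) and (T).*

**(a)** *If the noise is rigid, then $(u,\tau_m)$ is an $H^2$ solution for every $u_0\in V$ and every $m$.*

**(b)** *If the noise is not rigid, then $V_c\ne V$. For every $u_0$ in the open dense set $V\setminus V_c$, almost surely*
$$
\int_0^t\|u\|_{H^{3/2}}^2\,ds=\infty\qquad\text{for all }t\in(0,\tau).
$$
*Consequently, on any stochastic basis, every $H^2$ solution $(v,\sigma)$ with this datum has $\sigma=0$ a.s.*

**(c)** *If the $\zeta_n$ span a dense subspace of $H$, then $V_c=\{0\}$. The conclusion of (b) then holds for every $u_0\neq0$ in $V$.*

Part (b) applies to a single, arbitrarily small, nonzero $\zeta\in C^\infty_{c,\sigma}$ and to suitable $u_0\in C^\infty_{c,\sigma}$. For scalar SPDEs, boundary singularities are known to arise when the noise does not vanish at the boundary [16]. Here the pressure creates them even when the noise is supported far from the boundary.

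### 1.4. Method

Our method has a parallel in the finite element analysis of Li and Zhou [17]. Their natural comparison operator, the discrete Leray projection, cannot be applied to (2), because $Au$ lies only in a negative Stokes space. They replace it by a nearby operator built from the Stokes functional calculus. They control the errors through the fractional Stokes regularity that $P$ does preserve. They then close an $L^2$ estimate using the cancellation between the Itô correction and the quadratic variation.

We use the same fractional regularity for another comparison operator: the shift along the boundary in Nirenberg's difference quotient method. On a curved domain this shift cannot be applied to (2) directly either, since its adjoint in $H$ involves $P$ and need not preserve $V$. Using the Stokes functional calculus and a quarter of a derivative, we correct it to a group that is orthogonal on $H$ and preserves $V$. The corrected group acts on $V^*$ and almost commutes with the equation. Tangential regularity then follows from the basic energy inequality, which holds for noise of any size.

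## 2. Preliminaries

Constants $C$ depend only on $\mathcal O$, the charts, the noise and fixed exponents. Constants $C_T$ may also depend on $T$, **but not when $\theta=0$**.

Let $X_s=D(A^{s/2})$ with norm $\|A^{s/2}\cdot\|$. We use the following standard facts.

**(F1)** $P$ is bounded on $H^s$ for $0\le s\le1$, and $V=\{v\in H^1_0:\operatorname{div}v=0\}$. The orthogonal complement of $H$ in $L^2$ consists of gradients [22].

**(F2)** For $0\le s\le2$ we have $X_s=H\cap D((-\Delta_{\rm Dir})^{s/2})$, with equivalent norms [7]. By [18], it follows that:

- $X_s=H\cap H^s$ for $0\le s<1/2$;
- $X_s=V\cap H^s$ for $1\le s\le2$;
- every $v\in X_{1/2}$ satisfies $\int|v|^2/\operatorname{dist}(x,\partial\mathcal O)\,dx<\infty$.

The last integral diverges for an $H^1$ field with nonzero trace. Hence
$$
X_{1/2}\cap H^1=V. \tag{3}
$$

**(F3)** Coercive linear stochastic equations in a Gelfand triple have unique variational solutions, and Itô's formula holds for the square of the norm [19, Theorems 4.2.4 and 4.2.5]. We use these results with the usual localization.

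**(F4)** The Stokes semigroup is strongly continuous on $H\cap L^q$ for $2\le q<\infty$ [8].

Since $L_n+L_n'=\theta P(D\zeta_n+(D\zeta_n)^{\mathsf T})$ has order zero, there is a constant $c$ such that
$$
2\langle\mathcal Av,v\rangle-\sum_n\|L_nv\|^2=2\|v\|_V^2-\sum_n\big(L_nv,(L_n+L_n')v\big)\ge\tfrac74\|v\|_V^2-c\theta\|v\|^2. \tag{4}
$$
Write
$$
\mathcal E_\sigma(w)=\mathbb E\Big[\sup_{t\le\sigma}\|w\|^2+\int_0^\sigma\|\nabla w\|^2dt\Big],\qquad\|g\|^2=\sum_n\|g_n\|^2.
$$

**Lemma 4.** *Let $\sigma\le T$ be a stopping time. Let $w$ be adapted, with paths in $C([0,\sigma];H)\cap L^2(0,\sigma;V)$, and suppose that*
$$
dw+\mathcal Aw\,dt=f\,dt+\sum_n(L_nw+g_n)\,dW_n.
$$
*Here $f$ and $g$ are progressive, with paths in $L^2(0,\sigma;V^*)$ and $L^2(0,\sigma;\ell^2(H))$. Suppose also that*
$$
2\langle f,w\rangle\le\tfrac12\|w\|_V^2+\beta\|w\|^2+\varphi,
$$
*where $\beta,\varphi\ge0$ are progressive and $\int_0^\sigma\beta\,dt\le\Lambda$ for a constant $\Lambda$. Then*
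$$
\mathcal E_\sigma(w)\le C_Te^{\Lambda}\,\Xi,\qquad\Xi:=\mathbb E\Big[\|w(0)\|^2+\int_0^\sigma(\varphi+\|g\|^2)\,dt\Big].
$$
*One may always take $\beta=0$ and $\varphi=2\|f\|_{V^*}^2$.*

*Proof.* We have $\sum\|L_nw+g_n\|^2\le\sum\|L_nw\|^2+\frac14\|w\|_V^2+C\|g\|^2$. Itô's formula and (4) give
$$
d\|w\|^2+\|w\|_V^2dt\le\big[(c\theta+\beta)\|w\|^2+\varphi+C\|g\|^2\big]dt+2\sum_n(L_nw+g_n,w)\,dW_n.
$$
Use the integrating factor $\rho(t)=\exp(-\int_0^t(c\theta+\beta))$ and localize. Taking expectations gives $\mathbb E\int\rho\|w\|_V^2\le C\Xi$. By the Burkholder–Davis–Gundy inequality, the expected supremum of the weighted martingale is at most
$$
\tfrac12\mathbb E\sup\rho\|w\|^2+C\,\mathbb E\int\rho\,(\|w\|_V^2+\|g\|^2)\,dt.
$$
Hence $\mathbb E\sup\rho\|w\|^2\le C\Xi$. Remove the localization by Fatou's lemma and use $\rho\ge e^{-c\theta T-\Lambda}$. ∎

Let $(p,q)$ be as in Theorem 1(b), and let $1/r=1/2-1/q$. The Gagliardo–Nirenberg inequality gives $\|v\|_r\le C\|v\|^{1-d/q}\|\nabla v\|^{d/q}$ on $H^1_0$. By Young's inequality, for $a\ge0$ and $\eta>0$,
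$$
a\|v\|_r\le\eta\|\nabla v\|+C_\eta a^{p/2}\|v\|,\qquad v\in H^1_0. \tag{5}
$$

**Corollary 5.** *A Serrin solution with $\sigma\le T$ satisfies $\mathcal E_\sigma(u)\le C_T\|u_0\|^2$. Two Serrin solutions with the same datum agree on their common time interval.*

*Proof.* The first claim follows from Lemma 4, since $\langle\operatorname{Div}(u\otimes u),u\rangle=0$.

For the second, take $(p,q)=(4,2d)$ and $w=u-v$. Then $\|u\otimes u-v\otimes v\|\le(\|u\|_q+\|v\|_q)\|w\|_r$. By (5), Lemma 4 applies with $\varphi=0$, $g=0$ and $\beta=C(\|u\|_q+\|v\|_q)^4$, up to the time when $\int\beta$ reaches $\Lambda$. Let $\Lambda\to\infty$. ∎

## 3. Orthogonal shifts along the boundary

Fix one of the fields $Z_j$ and drop the index $j$. The Piola transform
$$
S_hv=(\det D\phi_h)\,(D\phi_h)^{-1}\,(v\circ\phi_h)
$$
is a one-parameter group with $\operatorname{div}S_hv=(\det D\phi_h)(\operatorname{div}v)\circ\phi_h$. It preserves $C^\infty_{c,\sigma}$, and so defines strongly continuous groups on $H$ and on $V$. All estimates in this section are for $|h|\le1$.

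**Proposition 6.** *There is a strongly continuous group $(U_h)$ of orthogonal operators on $H$ that preserves $V$ and satisfies*
$$
\|U_h-S_h\|_{H\to H}+\|U_h-S_h\|_{V\to V}\le C|h|. \tag{6}
$$

*Proof.* A change of variables gives $\|S_hv\|^2=\int G_hv\cdot v$, where $G_h(x)$ is a symmetric matrix depending smoothly on $(h,x)$. Let $\Sigma=\partial_hG_h|_{h=0}$, and put $Rv=P(\Sigma v)$ for $v\in H$. The operator $R$ is self-adjoint on $H$. The generator $\mathcal Z$ of $(S_h)$ on $H$ satisfies
$$
2(\mathcal Zv,v)=(Rv,v),\qquad v\in D(\mathcal Z). \tag{7}
$$
By (F1) and (F2), $R$ is bounded on $X_{1/4}$, although it need not preserve $V$. We construct an operator $K$, bounded on both $H$ and $V$, with $K+K^*=R$.

Let $(e_k)$ be an orthonormal basis of $H$ with $Ae_k=\lambda_ke_k$, and let $R_{ik}=(Re_k,e_i)$. Define $K$ by the matrix
$$
K_{ik}=\frac{\lambda_k}{\lambda_i+\lambda_k}R_{ik}.
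$$

We use a standard Schur multiplier argument. For $0<\alpha<1$, the function $m_\alpha(x)=e^{\alpha x}/(1+e^x)$ is a Schwartz function. Thus $m_\alpha(x)=\int\mu_\alpha(t)e^{\mathrm itx}dt$ with $\mu_\alpha\in L^1(\mathbb R)$. If $Q$ is bounded on the complexification of $H$, so is the strong integral $\int\mu_\alpha(t)A^{\mathrm it}QA^{-\mathrm it}dt$. Its matrix is
$$
m_\alpha(\log\lambda_i-\log\lambda_k)\,Q_{ik}=\frac{\lambda_i^\alpha\lambda_k^{1-\alpha}}{\lambda_i+\lambda_k}\,Q_{ik}. \tag{8}
$$

Because $R$ is bounded on $X_{1/4}$, the matrix $\lambda_i^{1/8}R_{ik}\lambda_k^{-1/8}$ is bounded on $\ell^2$. So is its transpose $Q_{ik}=\lambda_i^{-1/8}R_{ik}\lambda_k^{1/8}$. With this $Q$ and $\alpha=1/8$, the matrix (8) is $K_{ik}$. Hence $K$ is bounded on $H$.

With $Q=R$ and $\alpha=1/2$, the matrix (8) is $\lambda_i^{1/2}K_{ik}\lambda_k^{-1/2}$. Hence $K$ is bounded on $V$. Finally, $K_{ik}+K_{ki}=R_{ik}$.

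Let $(U_h)$ be the group on $H$ generated by the bounded perturbation $\mathcal Z-K$ [6, Section III.1]. By (7), $((\mathcal Z-K)v,v)=0$ on $D(\mathcal Z)$, so each $U_h$ is orthogonal. The Dyson–Phillips series
$$
U_h=\sum_{l\ge0}U_h^{(l)},\qquad U^{(0)}_h=S_h,\qquad U_h^{(l+1)}v=-\int_0^hS_{h-s}KU_s^{(l)}v\,ds,
$$
has $l$-th term of norm at most $C(C|h|)^l/l!$ on both $H$ and $V$. This proves that $U_h$ preserves $V$ and satisfies (6). ∎

By orthogonality, the formula $\langle U_hf,\psi\rangle=\langle f,U_{-h}\psi\rangle$ extends $U_h$ from $H$ to a bounded operator on $V^*$. We may therefore apply $U_h$ to equation (2).

**Lemma 7.** *The following estimates hold.*
$$
\|(U_h-I)v-\delta_hv\|\le C|h|\,\|v\|\quad(v\in H),\qquad\|(U_h-I)v-\delta_hv\|_{H^1}\le C|h|\,\|v\|_V\quad(v\in V), \tag{9}
$$
$$
\|[U_h,L_n]\|_{V\to H}\le C\gamma_n|h|,\qquad\|[U_h,\mathcal A]\|_{V\to V^*}\le C|h|, \tag{10}
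$$
$$
\|(U_h-I)\operatorname{Div}F\|_{V^*}\le\|\delta_hF\|+C|h|\,\|F\|. \tag{11}
$$

*Proof.* The matrix $(\det D\phi_h)(D\phi_h)^{-1}$ equals $I+O(h)$ in $C^1(\overline{\mathcal O})$. Together with (6), this gives (9).

For (10), consider the three bilinear forms

- $(\nabla v,\nabla w)$ on $V\times V$;
- $(L_nv,w)=(B_nv,w)$ on $V\times H$;
- $(L_n'v,w)=(-\zeta_n\cdot\nabla v+\theta(D\zeta_n)v,w)$ on $V\times H$.

Each is the integral of a local expression with Lipschitz coefficients. The projection $P$ has disappeared because $w\in H$.

Replace $(v,w)$ by $(S_hv,S_hw)$, apply the chain rule, and change variables by $\phi_h$. The result is a local form involving derivatives of at most the same orders. Its coefficients differ from the original ones, in the supremum norm, by $O(h)$ for the first form and by $O(\gamma_nh)$ for the others. By (6), replacing $S_h$ by $U_h$ causes errors of the same size. Since $U_h$ is orthogonal, we obtain
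$$
\|U_{-h}AU_h-A\|_{V\to V^*}\le C|h|,
$$
$$
\|U_{-h}L_nU_h-L_n\|_{V\to H}+\|U_{-h}L_n'U_h-L_n'\|_{V\to H}\le C\gamma_n|h|.
$$
Multiplying by $U_h$ gives the same bounds for the commutators. By duality, the bound for $[U_{-h},L_n']$ gives $\|[U_h,L_n]\|_{H\to V^*}\le C\gamma_n|h|$. Hence
$$
[U_h,L_n^2]=[U_h,L_n]L_n+L_n[U_h,L_n]
$$
has norm at most $C\gamma_n^2|h|$ from $V$ to $V^*$. Summing over $n$ proves (10).

For $\psi\in V$, the chain rule and (9) give $\|D(U_{-h}\psi)-(D\psi)\circ\phi_{-h}\|\le C|h|\,\|\psi\|_V$. A change of variables then yields
$$
\langle U_h\operatorname{Div}F,\psi\rangle=-\int(F\circ\phi_h):D\psi+O\big(|h|\,\|F\|\,\|\psi\|_V\big),
$$
which proves (11). ∎

Suppose now that $u$ is a variational solution of
$$
du+\mathcal Au\,dt=\operatorname{Div}F\,dt+\sum_nL_nu\,dW_n. \tag{12}
$$
Then $w=(U_h-I)u$ solves the equation of Lemma 4 with
$$
f=(U_h-I)\operatorname{Div}F-[U_h,\mathcal A]u,\qquad g_n=[U_h,L_n]u.
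$$
By Lemma 7,
$$
\|f\|_{V^*}\le\|\delta_hF\|+C|h|\big(\|F\|+\|u\|_V\big),\qquad\|g\|\le C|h|\,\|u\|_V. \tag{13}
$$

## 4. Tangential estimates

**Proposition 8 (linear estimate).** *Let $u(0)\in L^2(\Omega,\mathcal F_0;H_\star)$, and let $F\in L^2(\Omega\times(0,T);L^2_\star)$ be progressive. The variational solution of (12) has paths in $C([0,T];H_\star)\cap L^2(0,T;V_\star)$, and*
$$
\mathbb E\Big[\sup_{t\le T}\|u\|_{H_\star}^2+\int_0^T\|u\|_{V_\star}^2dt\Big]\le C_T\,\mathbb E\Big[\|u(0)\|_{H_\star}^2+\int_0^T\|F\|_{L^2_\star}^2dt\Big].
$$

*Proof.* The solution exists by (4) and (F3). Put $\Xi_0=\mathbb E[\|u(0)\|^2+\int_0^T\|F\|^2dt]$. Lemma 4 gives $\mathcal E_T(u)\le C_T\Xi_0$. Apply Lemma 4 again, to $(U^j_h-I)u$, and use (9) and (13). For $0<h\le1$ this gives
$$
\mathcal E_T(\delta_h^ju)\le C_T\,\mathbb E\Big[\|\delta^j_hu(0)\|^2+\int_0^T\|\delta_h^jF\|^2dt\Big]+C_Th^2\,\Xi_0.
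$$
Integrate against $dh/h^2$ and sum over $j$ to obtain the estimate.

We also get $\int_0^1\sup_t\|\delta_h^ju(t)\|^2h^{-2}dh<\infty$ a.s. Continuity in $H_\star$ therefore follows from continuity in $H$ by dominated convergence. ∎

**Proposition 9 (propagation under a Serrin condition).** *Let $(p,q)$ be as in Theorem 1(b). Let $(u,\sigma)$ be a Serrin solution with $\sigma\le T$ and $\int_0^\sigma\|u\|_q^p\,dt\le\Lambda$ a.s. Then*
$$
\mathcal E_\sigma(\delta^j_hu)\le C_{T,\Lambda}\big(\|\delta_h^ju_0\|^2+h^2\|u_0\|^2\big),\qquad0<h\le1. \tag{14}
$$

*Proof.* Take $F=-u\otimes u$ and $w=(U_h-I)u$. The product rule
$$
\delta_h(v\otimes v')=\delta_hv\otimes(v'\circ\phi_h)+v\otimes\delta_hv' \tag{15}
$$
gives $\|\delta_hF\|+h\|F\|\le C\|u\|_q(\|\delta_hu\|_r+h\|u\|_r)$. Insert this in (13), apply (5) with small $\eta$, and use (9). We get
$$
\|f\|_{V^*}\le\tfrac18\|w\|_V+C\|u\|_q^{p/2}\|w\|+Ch\big(\|u\|_V+\|u\|_q^{p/2}\|u\|\big).
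$$
Thus Lemma 4 applies with
$$
\beta=C\|u\|_q^p,\qquad\varphi=Ch^2\big(\|u\|_V^2+\|u\|_q^p\|u\|^2\big).
$$
By Corollary 5, $\mathbb E\int_0^\sigma(\varphi+\|g\|^2)\,dt\le C_T(1+\Lambda)h^2\|u_0\|^2$. A final use of (9) gives (14). ∎

From now on let $r_d=2d/(d-1)$, so that $1/r_d+1/(2d)=1/2$. Set
$$
Y=L^{2d}\cap L^{r_d}_\star,\qquad\|v\|_Y=\|v\|_{2d}+\|v\|_{L^{r_d}_\star}.
$$
The next lemma shows that half a tangential derivative controls the nonlinearity. For anisotropic spaces in the deterministic theory, see Iftimie [15].

**Lemma 10.** *We have*
$$
\|v\otimes v'\|_{L^2_\star}\le C\|v\|_Y\|v'\|_Y\quad(v,v'\in Y),\qquad\|v\|_Y^2\le C\|v\|_{H_\star}\|v\|_{V_\star}\quad(v\in V_\star).
$$

*Proof.* The first bound follows from (15) and Hölder's inequality.

Apply $\|f\|_{r_d}^2\le C\|f\|\,\|f\|_{H^1}$ to $v$ and to $\delta_h^jv$, and use Cauchy–Schwarz in $h$. This gives the required bound for $\|v\|_{L^{r_d}_\star}$. For $d=2$ we have $r_d=2d$, so the proof is complete.

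For $d=3$ it remains to bound $\|v\|_6$. Take a smooth partition of unity subordinate to the unit cubes of the charts, and let $\eta$ be one of its members. Let $f\in H^1(\mathbb R^3)$ be $\eta v$, written in the chart and extended by zero.

For $k=1,2$ and $0<h<1$, the difference $f(\cdot+h\mathbf e_k)-f$ is the coordinate expression of one of the $\delta_h^j(\eta v)$. For $X=L^2$ and $X=H^1$ we have $\|\delta_h^j(\eta v)\|_X\le C(\|\delta_h^jv\|_X+h\|v\|_X)$. Also,
$$
|\xi_k|\le C\Big(1+\int_0^1|e^{\mathrm ih\xi_k}-1|^2\frac{dh}{h^2}\Big).
$$
With $\xi'=(\xi_1,\xi_2)$, Plancherel's theorem therefore gives
$$
\int|\xi'|\,|\hat f|^2\le C\|v\|_{H_\star}^2,\qquad\int|\xi'|\,|\xi|^2|\hat f|^2\le C\|v\|_{V_\star}^2.
$$
Now use, in this order, the embedding $\dot H^{2/3}(\mathbb R^2)\subset L^6$, Minkowski's inequality, and the embedding $\dot H^{1/3}(\mathbb R)\subset L^6$. We obtain
$$
\|f\|_6^2\le C\int|\xi'|^{4/3}|\xi_3|^{2/3}|\hat f|^2\le C\int|\xi'|\,|\xi|\,|\hat f|^2\le C\|v\|_{H_\star}\|v\|_{V_\star}.
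$$
Summing over the partition of unity proves the lemma. ∎

## 5. Proof of Theorem 1

**Step 1: a truncated equation.** We truncate in a space-time norm, as in [5]. Fix $T$ and $\varepsilon>0$, and write $|v|_t=\|v\|_{L^4(0,t;Y)}$. Define
$$
\chi_v(t)=\min\{1,(2-|v|_t/\varepsilon)_+\},\qquad\Theta v=\chi_vv.
$$
Then
$$
|\Theta v|_T\le2\varepsilon,\qquad|\Theta v-\Theta v'|_T\le3|v-v'|_T. \tag{16}
$$
To see this, let $t_v=\sup\{t\le T:|v|_t\le2\varepsilon\}$. The function $\chi_v$ vanishes after $t_v$, which gives the first bound. For the second, assume $t_v\le t_{v'}$ and write
$$
\Theta v-\Theta v'=\chi_v(v-v')+(\chi_v-\chi_{v'})v'.
$$
The last term vanishes after $t_{v'}$, and $|\chi_v-\chi_{v'}|\le|v-v'|_T/\varepsilon$. This proves (16).

Fix a datum $a\in L^2(\Omega,\mathcal F_0;H_\star)$. To a progressive $v\in L^2(\Omega;L^4(0,T;Y))$, associate the solution of (12) with datum $a$ and $F=-\Theta v\otimes\Theta v$. Lemma 10 and (16) give, pathwise,
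$$
\|\Theta v\otimes\Theta v-\Theta v'\otimes\Theta v'\|_{L^2(0,T;L^2_\star)}\le C\varepsilon|v-v'|_T.
$$
Lemma 10 also gives
$$
|u|_T^2\le C\sup_{t\le T}\|u\|_{H_\star}\;\|u\|_{L^2(0,T;V_\star)}. \tag{17}
$$
By Proposition 8, the map just defined acts on the progressive elements of $L^2(\Omega;L^4(0,T;Y))$ with Lipschitz constant at most $C_T\varepsilon$. Choose $\varepsilon=\varepsilon_T$ so that this is at most $1/2$. The choice is independent of $a$, and is independent of $T$ when $\theta=0$.

Let $\tilde u^a$ be the fixed point. Then $\tilde u^0=0$, and the same estimates give
$$
\mathbb E\Big[\sup_{t\le T}\|\tilde u^a-\tilde u^{a'}\|_{H_\star}^2+|\tilde u^a-\tilde u^{a'}|_T^2\Big]\le C_T\,\mathbb E\|a-a'\|_{H_\star}^2. \tag{18}
$$
The process $\tilde u^a$ solves the untruncated equation up to the strictly positive stopping time
$$
\sigma_T^a=T\wedge\inf\{t:|\tilde u^a|_t\ge\varepsilon_T\}.
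$$

**Step 2: continuation.** Take $T=1$, $\tau_1=\sigma_1^{u_0}$, and $u=\tilde u^{u_0}$ on $[0,\tau_1]$. By (18), $u(\tau_1)\in L^2(\Omega;H_\star)$. Repeat Step 1 with this datum, the filtration $(\mathcal F_{\tau_1+t})$, and the Brownian motions $W_n(\tau_1+\cdot)-W_n(\tau_1)$.

Iterating gives strictly increasing stopping times $\tau_m\le m$ and Serrin solutions $(u,\tau_m)$ with the regularity stated in (a). They satisfy
$$
|u|_{\tau_m}^4\le m\varepsilon_1^4. \tag{19}
$$
Put $\tau=\lim\tau_m$. If $\tau<\infty$, all but finitely many steps have length less than one. Each such step contributes $\varepsilon_1^4$ to $\int\|u\|_Y^4\,dt$. Therefore
$$
|u|_\tau=\infty\quad\text{on }\{\tau<\infty\}. \tag{20}
$$

**Step 3: proof of (b) and (a).** Fix $T$ and $\Lambda$, and set
$$
\sigma_m=\tau_m\wedge T\wedge\inf\Big\{t<\tau:\int_0^t\|u\|_q^p\,ds>\Lambda\Big\}.
$$
Apply Proposition 9 on $[0,\sigma_m]$, integrate (14) against $dh/h^2$, and use Corollary 5 and (17). This gives
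$$
\sup_m\mathbb E|u|_{\sigma_m}^2\le C_{T,\Lambda}\|u_0\|_{H_\star}^2.
$$
On the event $\{\tau<T,\ \int_0^\tau\|u\|_q^p\,dt\le\Lambda\}$ we have $\sigma_m=\tau_m$, so $|u|_{\sigma_m}\uparrow\infty$ by (20). This event is therefore null. Letting $T,\Lambda\to\infty$ proves the blow-up criterion.

If $d=2$, Corollary 5 and Ladyzhenskaya's inequality give $u\in L^4(0,\tau\wedge T;L^4)$ a.s. Hence $\tau=\infty$, which completes (b).

Let $(v,\sigma)$ be another Serrin solution. By Corollary 5, $v=u$ on each $[0,\sigma\wedge\tau_m]$. On $\{\tau\le\sigma\}$ we then have $\tau<\infty$ and $\int_0^\tau\|u\|_{2d}^4\,dt<\infty$. By (b), this event is null. This proves (a).

**Step 4: proof of (c) and (d).** By (a), $\tau>\sigma_T^{u_0}$. Hence
$$
\mathbb P(\tau\le T)\le\mathbb P\big(|\tilde u^{u_0}|_T\ge\varepsilon_T\big)\le C_T\|u_0\|_{H_\star}^2,
$$
by (18) with $a'=0$. When $\theta=0$ we may let $T\to\infty$. This proves (c).

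For (d), take $T=1$ and $\sigma=1\wedge\inf\{t:|\tilde u^{u_0}|_t\ge\varepsilon_1/2\}$. On the event $|\tilde u^{u_0}-\tilde u^{v_0}|_1<\varepsilon_1/2$ we have $\sigma\le\sigma_1^{v_0}<\tau'$, and both truncations are inactive on $[0,\sigma]$. Now apply (18) and Chebyshev's inequality.

**Step 5: proof of (e).** For $u_0\in V$ we have $\|\delta^j_hu_0\|\le Ch\|u_0\|_V$. By (19) and Proposition 9,
$$
\mathcal E_{\tau_m}(h^{-1}\delta_h^ju)\le C_m\|u_0\|_V^2,\qquad 0<h\le1.
$$
By Fatou's lemma, for almost every $\omega$ there is a sequence $h\to0$ along which $h^{-1}\delta_h^ju$ is bounded in $L^\infty(0,\tau_m;L^2)\cap L^2(0,\tau_m;H^1_0)$. Its distributional limit is $Z_j\cdot\nabla u$, which therefore lies in the same space. The $Z_j$ span $\mathbb R^d$ at each interior point, so interior $H^2$ regularity follows.

**Step 6: proof of (f).** For $\theta=0$ the noise cancels, and Serrin's argument [21] applies. Indeed $L_n'=-L_n$, so for $v,v'\in V$,
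$$
(L_nv,v')+(v,L_nv')=0,\qquad\langle\mathcal Av,v'\rangle+\langle\mathcal Av',v\rangle-\sum_n(L_nv,L_nv')=2(\nabla v,\nabla v').
$$
In particular, Itô's formula shows that $u$ satisfies the energy equality.

Apply Itô's product formula in $H$ to $(e^{-sA}u,e^{-sA}v)$ on $[0,T\wedge\tau_m]$, and let $s\downarrow0$. The linear and stochastic terms converge by dominated convergence. The term containing $\operatorname{Div}(u\otimes u)$ converges because $u\otimes u\in L^2_tL^2_x$. For the remaining term, $v\cdot\nabla v\in L^{4/3}_tL^{(2d)'}_x$, and $e^{-2sA}u\to u$ in $L^4_tL^{2d}_x$ by (F4).

Put $w=v-u$. Using $(v\cdot\nabla v,u)+(u\cdot\nabla u,v)=(w\cdot\nabla w,u)$, we obtain
$$
(u,v)(t)=\|u_0\|^2-2\int_0^t(\nabla u,\nabla v)-\int_0^t(w\cdot\nabla w,u).
$$
Combine this with the energy relations for $u$ and $v$, and use (5):
$$
\|w(t)\|^2+2\int_0^t\|w\|_V^2\le2\int_0^t(w\cdot\nabla w,u)\le\int_0^t\big(\|w\|_V^2+C\|u\|_{2d}^4\|w\|^2\big).
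$$
Gronwall's lemma gives $w=0$. ∎

## 6. Proof of Theorem 2

Fix $m$ and work on $[0,\tau_m]$. All statements about paths hold almost surely. Put
$$
N_0=\|u\|+\sum_j\|Z_j\cdot\nabla u\|,\qquad N_1=\|u\|_V+\sum_j\|Z_j\cdot\nabla u\|_{H^1}.
$$
By Theorem 1(e), $N_0\in L^\infty_t$ and $N_1\in L^2_t$.

**Step 1: $u\cdot\nabla u\in L^2_tL^2_x$.** In the unit cube of a chart, write $u\cdot\nabla u=\sum_ku^k\partial_{y_k}u$, where $u^k=u\cdot\nabla y_k$.

In an interior chart, or for $k<d$ in a boundary chart, $\partial_{y_k}u$ is one of the $Z_j\cdot\nabla u$. It belongs to $L^4_tL^{r_d}_x$ by interpolation, while $u^k\in L^4_tL^{2d}_x$. These products therefore lie in $L^2_tL^2_x$.

It remains to treat $u^d\partial_{y_d}u$ on the half-cube $\Gamma=(-1,1)^{d-1}\times(0,1)$. Incompressibility reads $\sum_k\partial_{y_k}(Ju^k)=0$, where $J$ is the smooth positive volume density. It expresses $\partial_{y_d}u^d$ through $u$ and its tangential derivatives. Hence $\|u^d\|_{H^1(\Gamma)}\le CN_0$. The trace theorem on the slices $\{y_d=\text{const}\}$ and the Sobolev inequality in $y'$ give
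$$
\|u^d\partial_{y_d}u\|_{L^2(\Gamma)}\le\|u^d\|_{L^\infty_{y_d}L^4_{y'}}\|\partial_{y_d}u\|_{L^2_{y_d}L^4_{y'}}\le CN_0N_1.
$$
The right side is in $L^2_t$.

**Step 2: splitting the noise.** By (T), we can write
$$
\zeta_n=\sum_ja_{nj}Z_j,\qquad\|a_{nj}\|_{W^{1,\infty}}\le C\|\zeta_n\|_{W^{2,\infty}}.
$$
To do so, use a partition of unity and, in the boundary charts, the formula $\zeta_n^d(y)=y_d\int_0^1(\partial_{y_d}\zeta_n^d)(y',sy_d)\,ds$. Consequently
$$
g_n:=\zeta_n\cdot\nabla u-u\cdot\nabla\zeta_n
$$
lies in $H^1_0$ for almost every $t$. It is the Lie bracket of two divergence-free fields, so it lies in $V$. Since $B_nu=g_n+M_nu$,
$$
L_nu=g_n+b_n,\qquad b_n:=P(M_nu).
$$
By (F1) and (F2), for $0\le s<1/2$,
$$
\|g_n\|_V+\|b_n\|_{H^1}\le C\|\zeta_n\|_{W^{2,\infty}}N_1,\qquad\|b_n\|_{X_s}\le C_s\|\zeta_n\|_{W^{2,\infty}}\|u\|_{X_s}. \tag{21}
$$
Integration by parts shows that the extension $L_n:H\to V^*$ equals $PB_n$ on $H\cap H^1$. Thus $\|L_n^2u\|\le C\|\zeta_n\|_{W^{2,\infty}}^2N_1$. Together with Step 1, this gives
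$$
f:=\tfrac12\sum_nL_n^2u-P(u\cdot\nabla u)\in L^2_tH.
$$

Extend $f$, $g_n$ and $b_n$ by zero to $[0,m]$. By uniqueness for the linear equation, $u=\bar u+z$ on $[0,\tau_m]$, where
$$
d\bar u+A\bar u\,dt=f\,dt+\sum_ng_n\,dW_n,\qquad\bar u(0)=u_0,
$$
$$
dz+Az\,dt=\sum_nb_n\,dW_n,\qquad z(0)=0.
$$

**Step 3: regularity.** Apply (F3) in the triples $X_{s+1}\subset X_s\subset X_{s-1}$. Taking $s=1$ for $\bar u$ and $0\le s<1/2$ for $z$, we get
$$
\bar u\in C_tV\cap L^2_tX_2,\qquad z\in C_tX_s\cap L^2_tX_{1+s}. \tag{22}
$$
This proves $u\in L^2_tH^{s}$ for all $s<3/2$. It also shows that $u\in C_tX_{1/4}$.

To prove continuity in $V$, stop when $\|u\|_{X_{1/4}}$ reaches a given level, and set $b_n=0$ afterwards. By (21), we may thus assume that $\sum_n\|b_n\|_{X_{1/4}}^2$ is bounded by a deterministic constant. For $\gamma\in\{0,1/16\}$, the spectral theorem then gives
$$
\sum_n\|A^{1/2+\gamma}e^{-tA}b_n\|^2\le Ct^{-3/4-2\gamma},\qquad\|(e^{-tA}-I)A^{-1/16}\|_{H\to H}\le t^{1/16}.
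$$
Apply the Burkholder–Davis–Gundy inequality to $z(t)=\sum_n\int_0^te^{-(t-s)A}b_n(s)\,dW_n(s)$. For $t'<t\le m$ and every integer $l\ge1$,
$$
\mathbb E\|z(t)-z(t')\|_V^{2l}\le C_l\Big(\int_{t'}^t(t-s)^{-3/4}ds+(t-t')^{1/8}\int_0^{t'}(t'-s)^{-7/8}ds\Big)^l\le C_{l,m}(t-t')^{l/8}.
$$
Kolmogorov's criterion gives $z\in C_tV$. Hence $u\in C_tV$.

**Step 4: the endpoint.** Let $\Pi_k$ be the projection onto the first $k$ eigenfunctions of $A$. Itô's formula gives, for all $t_1<t_2$,
$$
\int_{t_1}^{t_2}\sum_n\|\Pi_kb_n\|_{X_{1/2}}^2dt=\Big[\|\Pi_kz\|_{X_{1/2}}^2-I_k\Big]_{t_1}^{t_2}+2\int_{t_1}^{t_2}\|\Pi_kz\|_{X_{3/2}}^2dt, \tag{23}
$$
where
$$
I_k(t)=2\sum_n\int_0^t(\Pi_kA^{1/2}z,b_n)\,dW_n.
$$
We have $z\in C_tV$ and $(b_n)\in L^2_t\ell^2(H)$. By dominated convergence for stochastic integrals, $I_k$ converges in probability, uniformly on $[0,m]$. Pass to a subsequence that converges uniformly almost surely. The exceptional set does not depend on $t_1$ or $t_2$.

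Fix $\omega$ outside this set. Suppose that $t_2\le\tau_m$ and $u\in L^2(t_1,t_2;H^{3/2})$. By (F2) and (22), $z=u-\bar u\in L^2(t_1,t_2;X_{3/2})$. The right side of (23) is then bounded along the subsequence.

By monotone convergence, $b_n(t)\in X_{1/2}$ for all $n$ and almost every $t\in(t_1,t_2)$. Since also $b_n(t)\in H^1$, identity (3) gives $b_n(t)\in V$. This says that $u(t)\in V_c$. As $u$ is continuous in $V$ and $V_c$ is closed, the inclusion holds for all $t\in[t_1,t_2]$. ∎

## 7. Proof of Theorem 3

**Part (a).** We show that $b_n=0$. Then $u=\bar u$, and (22) gives the claim.

If $\theta=1$ or $d=3$, rigidity gives $M_n=0$. If $\theta=0$ and $d=2$, then $\zeta_n$ is affine, and $M_n$ is a constant multiple of the rotation by a right angle. This rotation maps each field in $C^\infty_{c,\sigma}$ to the gradient of a stream function. By density, $PM_n=0$ on $H$.

**An identity on $V_c$.** Let $v\in V_c$ and $\zeta=\zeta_n$. The field $(I-P)M_nv$ is curl-free. It lies in $H^1_0$, because both $M_nv$ and $P(M_nv)$ do. Its extension by zero is therefore curl-free on $\mathbb R^d$. Since $d\ge2$, this extension is the gradient of a compactly supported function. It is thus orthogonal to $\nabla\Phi$ for every harmonic polynomial $\Phi$.

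The field $P(M_nv)$ is orthogonal to all gradients. Hence $(M_nv,\nabla\Phi)=0$, that is,
$$
(v\cdot\nabla\zeta,\nabla\Phi)+\theta\,(v,\nabla\Phi\cdot\nabla\zeta)=0.
$$
Integrating by parts, and using $v\in V$ and $\Delta\Phi=0$, gives two forms of this identity:
$$
\big(v,\ (D^2\Phi)\zeta-\theta\,\nabla\Phi\cdot\nabla\zeta\big)=0, \tag{24}
$$
$$
\big(\zeta,\ (D^2\Phi)v+\theta\,\nabla\Phi\cdot\nabla v\big)=0. \tag{25}
$$

**Part (b).** Suppose that $V_c=V$. We show that the noise is rigid.

By (24), the field $(D^2\Phi)\zeta-\theta\,\nabla\Phi\cdot\nabla\zeta$ is a gradient, so its Jacobian is symmetric. Put $G=D\zeta$. Taking $\Phi=x_k$ shows that $\theta\,\partial_kG$ is symmetric for each $k$.

Next take $\Phi=\frac12Qx\cdot x$, with $Q$ symmetric and trace-free. The Jacobian is
$$
QG-\theta GQ-\theta(Qx\cdot\nabla)G.
$$
Its last term is symmetric, so $QG-\theta GQ$ is symmetric. Write $G=E+N$, with $E$ symmetric and $N$ antisymmetric. At almost every point we obtain, for all such $Q$,
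$$
(1+\theta)(QE-EQ)+(1-\theta)(QN+NQ)=0. \tag{26}
$$

The second term vanishes in every case:

- If $\theta=1$, its coefficient is zero.
- If $d=2$, trace-free symmetric matrices anticommute with antisymmetric ones.
- If $\theta=0$ and $d=3$, choose an orthonormal basis diagonalizing $E$, and take $Q=\operatorname{diag}(q_1,q_2,q_3)$. Then (26) reads $(q_i+q_k)N_{ik}=0$ whenever $q_1+q_2+q_3=0$. This forces $N=0$.

Thus $E$ commutes with every symmetric matrix, and so is a multiple of the identity. Since $\operatorname{tr}E=\operatorname{div}\zeta=0$, we conclude that $E=0$. In the third case $G=0$, so $\zeta$ is constant, and a constant field tangent to the boundary of a bounded domain is zero. Hence the noise is rigid.

For non-rigid noise, $V_c$ is therefore a proper closed subspace of $V$. Its complement is open and dense, and meets $C^\infty_{c,\sigma}$. If $u_0\notin V_c$, Theorem 2 with $t_1=0$ shows that a.s. $u\notin L^2(0,t;H^{3/2})$ for every $t\in(0,\tau)$. By Theorem 1(a), an $H^2$ solution $(v,\sigma)$ coincides with $u$ on $[0,\sigma]$. Hence $\sigma=0$ a.s.

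**Part (c).** Let $v\in V_c$. By (25) and density, $(D^2\Phi)v+\theta\,\nabla\Phi\cdot\nabla v$ is orthogonal to $H$.

If $\theta=1$, take $\Phi=x_k$. Then $\partial_kv\perp H$. But $\partial_kv\in H$, because $v$ is an $H^1$ limit of fields in $C^\infty_{c,\sigma}$. So $\nabla v=0$, and $v=0$.

If $\theta=0$, the field $Qv$ is a gradient for every trace-free symmetric $Q$. The argument following (26), applied to $G=Dv$, gives $Dv+(Dv)^{\mathsf T}=0$. On $V$ we have $\|Dv+(Dv)^{\mathsf T}\|^2=2\|\nabla v\|^2$, so again $v=0$. ∎
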